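\documentclass{amsart}
\usepackage{amsthm,amssymb,mathtools}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Or}{\operatorname{Or}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Hopf braces and polynomial structures on nilpotent groups}
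\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A finitely generated torsion-free nilpotent group of class $c\geq2$ acts properly and cocompactly on a Euclidean space by polynomial maps of degree at most $c-1$. We prove that this bound is optimal up to a constant factor. Thus the affine defect of Dekimpe, Igodt and Lee is unbounded, and its largest value in class $c$ grows linearly with $c$. The proof combines the enveloping algebra of a matrix algebra with the Euler class of Thompson's group. We obtain similar bounds for the additive nilpotency class of Hopf braces and of finite skew braces.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{polynomial structure} of degree at most $d$ on a group $H$ is a properly discontinuous and cocompact action of $H$ on some $\R^n$ in which every element acts by a polynomial map of degree at most $d$. For $d=1$ one speaks of an \emph{affine structure}.

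Milnor asked whether every torsion-free polycyclic-by-finite group has an affine structure~\cite{Milnor}. This is so for nilpotent groups of class at most three~\cite{Scheuneman}, but Benoist~\cite{Benoist} and Burde and Grunewald~\cite{BG} found nilpotent counterexamples. Polynomial structures were then proposed as a substitute. Dekimpe and Igodt proved that every polycyclic-by-finite group has one~\cite{DI}, and Benoist and Dekimpe proved that it is unique up to a polynomial change of coordinates~\cite{BD}.

The degree, however, depends on the coordinates. Dekimpe, Igodt and Lee used the least possible degree to define the \emph{affine defect} of a nilpotent group, and showed that the counterexamples known to them have structures of degree two~\cite{DIL}. This leaves the problem of how large the defect can be. In particular, does Milnor's question have a positive answer when degree one is replaced by some other fixed degree? We know of no published example that needs degree three.

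In this work we solve this problem. Let $D(c)$ be the least $d$ such that every finitely generated torsion-free nilpotent group of class at most $c$ has a polynomial structure of degree at most $d$. We prove that
\[
\frac{c}{550}<D(c)\leq c-1\qquad\text{for all }c\geq2.
\]
The upper bound is the known one~\cite{DIL}. No attempt is made to optimize the constant.

As in Benoist's work, the obstruction comes from linear representations. The counterexamples above are Lie algebras of dimension $n$ with no faithful module of dimension $n+1$; see~\cite{BEG,BM,Burde} for later work. To obtain a degree that is linear in the class we must exclude all dimensions up to $n^{\epsilon c}$, for a fixed $\epsilon>0$. Up to the value of $\epsilon$, this is the whole range left open by Birkhoff's construction~\cite{Birkhoff}.

We phrase one computation using the notion of Hopf brace, due to Angiono, Galindo and Vendramin~\cite{AGV}. The enveloping algebra of a matrix algebra is a Hopf brace, so it has a second product, which is commutative. Consider a cycle of matrix units. Multiplying them with the commutative product yields a trace. Rewriting the result with the usual product shows that, for a small module, this trace is computed by cutting words in few places. We construct nilpotent algebras of small class for which the Euler class of a group acting on the circle rules out such a formula.

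The plan is the following. Section~\ref{braces} describes the Hopf brace of an associative algebra. In Section~\ref{euler} we construct the nilpotent algebras, see Proposition~\ref{pro:J}. Section~\ref{matrices} deals with central extensions of matrix algebras over them, and contains the key step, Theorem~\ref{thm:ideal}. The bound for $D(c)$ is proved in Section~\ref{polynomial}, see Theorem~\ref{thm:main}. In Section~\ref{cocycles} we give applications to bijective $1$-cocycles and skew braces.

\section{The Hopf brace of an associative algebra}
\label{braces}

Unless stated otherwise, vector spaces are over $\Q$. Associative algebras need not have a unit.

Recall from~\cite[\S1]{AGV} that a \emph{Hopf brace} is a coalgebra $A$ with two Hopf algebra structures $(A,\cdot)$ and $(A,\circ)$ such that
\[
a\circ(b\cdot c)=(a_1\circ b)\cdot S(a_2)\cdot(a_3\circ c),\qquad a,b,c\in A,
\]
where $S$ is the antipode of $(A,\cdot)$. The formula $a\rightharpoonup b=S(a_1)\cdot(a_2\circ b)$ makes $(A,\cdot)$ a module-algebra over $(A,\circ)$, and
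\begin{equation}
\label{eq:circ}
a\circ b=a_1\cdot(a_2\rightharpoonup b).
\end{equation}

An associative algebra $B$ is left symmetric. By~\cite[\S4]{AGV}, the enveloping algebra $\cU(B)$ of its commutator Lie algebra is therefore a Hopf brace; see also~\cite{OG}. Here $\circ$ is the usual product, $(\cU(B),\cdot)$ is the symmetric algebra of $B$, and $x\rightharpoonup y=xy$ for $x,y\in B$. For $x\in B$ the map $x\rightharpoonup(-)$ is a derivation of the symmetric algebra, and~\eqref{eq:circ} reads
\begin{equation}
\label{eq:primitive}
x\circ b=x\cdot b+x\rightharpoonup b,\qquad b\in\cU(B).
\end{equation}
It follows by induction on the degree that automorphisms of $B$ preserve both products.

\begin{notation}
Let $\Lambda=\Q[t_1,\dots,t_k]/(t_1^2,\dots,t_k^2)$, with maximal ideal $\m$. We extend all maps $\Lambda$-linearly and write $\langle\,\cdot\,\rangle$ for the coefficient of $t_1\cdots t_k$. For $Y\in B\otimes\m$ let
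\[
E(Y)=\sum_{j\geq0}\frac{Y^{\cdot j}}{j!}\in\cU(B)\otimes\Lambda .
\]
\end{notation}

\begin{lem}
\label{lem:E}
The following statements hold:
\begin{enumerate}
\item $\langle E(t_1x_1+\dots+t_kx_k)\rangle=x_1\cdot x_2\cdots x_k$ for all $x_1,\dots,x_k\in B$.
\item $E(Y)\circ E(Y')=E(Y+Y'+YY')$ for all $Y,Y'\in B\otimes\m$.
\item If $C\subseteq B$ is a subspace with $C^2=0$ and $Y\in C\otimes\m$, then $E(Y)=\sum_jY^{\circ j}/j!$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item is clear and the third follows from~\eqref{eq:primitive}. Let $x,y\in B$. By~\eqref{eq:primitive},
\[
(x\cdot b)\rightharpoonup y=x\rightharpoonup(b\rightharpoonup y)-(x\rightharpoonup b)\rightharpoonup y .
\]
For $b\in B$ this vanishes by associativity. By induction, all symmetric powers of degree at least two act as zero on $B$. Hence $E(Y)\rightharpoonup Y'=Y'+YY'$. Since $E(Y)$ is group-like, it acts by an automorphism of the symmetric algebra. Now~\eqref{eq:circ} gives
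\[
E(Y)\circ E(Y')=E(Y)\cdot E(Y'+YY')=E(Y+Y'+YY').\qedhere
\]
\end{proof}

\section{Nilpotent algebras and the Euler class}
\label{euler}

\begin{notation}
For an associative algebra $J$ let $P=\bigoplus_{k\geq1}J^{\otimes k}$ be the free algebra on the vector space $J$. It is spanned by the \emph{words} $[a_1]\cdots[a_k]$ with \emph{letters} $a_i\in J$. Let $P\to J$, $w\mapsto\bar w$, be the homomorphism given by $[a]\mapsto a$, and put
\[
\Omega(a,b)=[a][b]-[ab],\qquad a,b\in J.
\]
A \emph{trace} is a linear map $f\colon P\to\Q$ such that $f(vw)=f(wv)$ for all $v,w\in P$.
\end{notation}

The goal of this section is the following result.

\begin{pro}
\label{pro:J}
Let $K\geq1$. There exist a finite-dimensional algebra $J$ with $J^{16K+1}=0$, a bilinear form $\varphi$ on $J$, a linear map $\tau\colon P\to\Q$ and an element $\xi\in P$ such that:
\begin{enumerate}
\item $\tau(vw-wv)=\varphi(\bar v,\bar w)$ for all $v,w\in P$;
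\item $\varphi(a,b)\neq0$ for some commuting elements $a,b\in J$;
\item $\xi$ is a linear combination of products $\Omega(a_1,b_1)\cdots\Omega(a_K,b_K)$;
\item $\tau(\xi)\neq0$, and $f(\xi)=0$ for every trace $f$.
\end{enumerate}
\end{pro}

The construction is guided by Quillen's description of cyclic homology through free presentations~\cite{Quillen2}, and by Burghelea's computation for group algebras~\cite{Burghelea}, in which the periodicity operator is given by an Euler class. We give direct proofs.

On $k$-fold tensors over an associative algebra one has the usual operators
\begin{align*}
b'(a_1\otimes\dots\otimes a_k)&=\sum_{i=1}^{k-1}(-1)^{i-1}a_1\otimes\dots\otimes a_ia_{i+1}\otimes\dots\otimes a_k,\\
b(a_1\otimes\dots\otimes a_k)&=b'(a_1\otimes\dots\otimes a_k)+(-1)^{k-1}a_ka_1\otimes a_2\otimes\dots\otimes a_{k-1},\\
\lambda(a_1\otimes\dots\otimes a_k)&=(-1)^{k-1}a_k\otimes a_1\otimes\dots\otimes a_{k-1},
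\end{align*}
and $N=1+\lambda+\dots+\lambda^{k-1}$. They satisfy $N(1-\lambda)=0$ and $b'N=Nb$, see~\cite[\S2.1]{Loday}. The next lemma is Quillen's Chern--Simons argument~\cite{Quillen1}.

\begin{lem}
\label{lem:CS}
Let $x\in J^{\otimes2K}$ be such that $Nbx=0$, and define
\[
\Omega^K(a_1\otimes\dots\otimes a_{2K})=\Omega(a_1,a_2)\cdots\Omega(a_{2K-1},a_{2K}).
\]
Then every trace $f$ vanishes on $\Omega^K(Nx)$.
\end{lem}

\begin{proof}
The linear maps $J^{\otimes k}\to P$, $k\geq1$, form a differential graded algebra under concatenation, with differential $d\alpha=-\alpha b'$. For $\alpha$ of degree $2K$ put $\natural\alpha=f(\alpha(Nx))$. Since $f$ is a trace, $\natural(\alpha\beta)=(-1)^{|\alpha||\beta|}\natural(\beta\alpha)$. Since $b'Nx=Nbx=0$, we have $\natural(d\alpha)=0$.

Let $\sigma(a)=[a]$ and $\Omega_s=s\,d\sigma+s^2\sigma^2$. Then $\Omega_0=0$, $\Omega_1=\Omega$ and $d\Omega_s=s(\Omega_s\sigma-\sigma\Omega_s)$. Therefore
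\[
d(\sigma\Omega_s^{K-1})=(d\sigma)\,\Omega_s^{K-1}+s\sigma^2\Omega_s^{K-1}-s\sigma\Omega_s^{K-1}\sigma,
\]
and hence
\[
\frac{d}{ds}\natural(\Omega_s^K)=K\natural\bigl((d\sigma+2s\sigma^2)\Omega_s^{K-1}\bigr)=K\natural\, d(\sigma\Omega_s^{K-1})=0.
\]
Thus $\natural(\Omega_1^K)=\natural(\Omega_0^K)=0$.
\end{proof}

To find a suitable $x$ we need a known fact on flag complexes, compare~\cite{Meshulam}. We include a proof because our complex is infinite.

\begin{lem}
\label{lem:flag}
Let $X$ be a flag complex in which every set of at most $2d+2$ vertices has a common neighbour. Then $\widetilde H_i(X;\Q)=0$ for all $i\leq d$.
\end{lem}

\begin{proof}
For a set $W$ of vertices let $X_W$ be the full subcomplex on the common neighbours of $W$. We prove by induction on $i\geq-1$ that $\widetilde H_i(X_W;\Q)=0$ whenever $|W|+2i\leq2d$. The case $i=-1$ is the hypothesis.

Let $y$ be a reduced $i$-cycle of $X_W$ with $i\geq0$, and fix a vertex $w$ of $X_W$. Call a vertex \emph{bad} if it is neither $w$ nor a neighbour of $w$. Let $s$ be the largest number of bad vertices in a simplex of $y$. If $s=0$, then $y$ lies in a cone and is a boundary.

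Otherwise let $\sigma$ be a set of $s$ bad vertices in a simplex of $y$. Write $y=\sigma*y'+y''$, where no simplex of $y''$ contains $\sigma$. Then $y'$ is a reduced $(i-s)$-cycle of $X_{W\cup\sigma\cup\{w\}}$. Since $|W|+s+1+2(i-s)\leq2d$, we have $y'=\partial y_1$ in that complex. Adding $\pm\partial(\sigma*y_1)$ to $y$ removes the simplices that contain $\sigma$, and only introduces simplices with $s-1$ bad vertices. After finitely many steps $s=0$.
\end{proof}

Let $T$ be Thompson's group acting on the circle $\R/\Z$, and let $\widetilde T$ be the group of all lifts of its elements to $\R$. We use two known facts.
\begin{itemize}
\item All powers of the Euler class, that is, of the class of the central extension $\widetilde T\to T$, are nonzero in $H^*(T;\Q)$, see~\cite{GS}.
\item For an orientation-preserving action of a group on a circle, the orientation cocycle represents $-2$ times the rational Euler class, see~\cite[Chapter 10]{Frigerio}. This cocycle takes the value $\pm1$ on three distinct points, according to their cyclic order, and the value $0$ on other triples.
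\end{itemize}

\begin{notation}
Fix $K\geq1$ and put $L=16K$. Let $\Gamma=\widetilde T\times\Z$, acting on $\R$ through the first factor, and let $\chi\colon\Gamma\to\Z$ be the second projection. Let $\zeta\in\widetilde T$ be the translation by $L$; it is central in $\Gamma$. Define the semigroup
\[
\Gamma^+=\{\gamma\in\Gamma:\gamma(t)\geq t+1\text{ for all }t\in\R\},
\]
and the linear map
\[
\psi(\gamma_1\otimes\dots\otimes\gamma_{2K})=\chi(\gamma_1)+\chi(\gamma_3)+\dots+\chi(\gamma_{2K-1}).
\]
\end{notation}

\begin{lem}
\label{lem:cycle}
There is a linear combination $x$ of tensors $\gamma_1\otimes\dots\otimes\gamma_{2K}$, with $\gamma_i\in\Gamma^+$ and $\gamma_1\cdots\gamma_{2K}=\zeta$, such that $Nbx=0$ and $\psi(x)\neq0$.
\end{lem}

\begin{proof}
Let $T_L=\widetilde T/\langle\zeta\rangle$ and $G=\Gamma/\langle\zeta\rangle=T_L\times\Z$. The group $G$ acts on $\R/L\Z$. We call $p(0)\in\R/L\Z$ the \emph{position} of $p\in G$. We compute the cohomology of $G$ with homogeneous cochains. Alternation $\Alt$ commutes with the coboundary $\delta$ and induces the identity in rational cohomology.

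We first construct a nontrivial cocycle. The map $T_L\to T$ has finite kernel, so it induces an isomorphism in rational cohomology. It pulls back the Euler class of $T$ to $L$ times the Euler class of $T_L$. Let $\Or$ be the orientation cocycle of the positions, and put
\[
\beta=\Alt(\Or\cup\dots\cup\Or)\qquad\text{($K-1$ factors)}.
\]
By the two facts above and the K\"unneth formula, $[\chi]\cup[\beta]\neq0$ in $H^{2K-1}(G;\Q)$. On tuples with distinct positions in positive cyclic order, $\beta$ takes a constant value $\kappa$.

The coboundary of the non-invariant cochain $\chi(p_0)\beta(p_0,\dots,p_{2K-2})$ is
\[
(\chi(p_1)-\chi(p_0))\,\beta(p_1,\dots,p_{2K-1}).
\]
Hence $[\chi]\cup[\beta]$ is represented by the invariant alternating cocycle $\delta\eta$, where
\[
\eta(p_0,\dots,p_{2K-2})=\frac{\chi(p_0)+\dots+\chi(p_{2K-2})}{2K-1}\,\beta(p_0,\dots,p_{2K-2}).
\]
On tuples with distinct positions in positive cyclic order,
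\begin{equation}
\label{eq:eta}
\delta\eta(p_0,\dots,p_{2K-1})=-\frac{\kappa}{2K-1}\sum_{i=0}^{2K-1}(-1)^i\chi(p_i).
\end{equation}

Next we construct a complex. For $p,p'\in\Gamma$ write $p\prec p'$ if $p^{-1}p'\in\Gamma^+$, that is, if $p'(t)\geq p(t)+1$ for all $t$. This holds whenever $p'(0)\geq p(0)+2$, because $p$ and $p'$ are increasing and commute with integer translations. Let $X$ be the flag complex with vertex set $G$ in which two vertices are adjacent if they have lifts with $p\prec p'\prec\zeta p$. The group $G$ acts on $X$ by left multiplication.

Two vertices are adjacent if their positions are at distance at least $2$. Each of the $L$ integer points of $\R/L\Z$ is the position of a vertex, and each vertex is at distance less than $2$ from at most four of these points. Thus any $4K-2$ vertices have a common neighbour. By Lemma~\ref{lem:flag}, $\widetilde H_i(X;\Q)=0$ for $i\leq2K-2$.

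Consequently there is an augmentation-preserving $G$-equivariant chain map, defined in degrees at most $2K-1$, from the standard free resolution of $\Q$ to the oriented chain complex of $X$. The latter sits in the acyclic oriented chain complex of the full simplex on $G$. There our map is equivariantly homotopic to the natural projection. Apply it to a cycle of $G$ on which $[\chi]\cup[\beta]$ does not vanish. We obtain a cycle $y\in C_{2K-1}(X;\Q)_G$ with $\delta\eta(y)\neq0$.

Finally we translate $y$ into tensors. List the vertices of a simplex of $X$ in the cyclic order of their positions. They have lifts $p_0\prec p_1\prec\dots\prec p_{k-1}\prec p_k=\zeta p_0$. Send the simplex to $\gamma_1\otimes\dots\otimes\gamma_k$, where $\gamma_i=p_{i-1}^{-1}p_i$. Modulo the image of $1-\lambda$, this is well defined on coinvariants and carries $\partial$ to $-b$. So $y$ gives an element $x$ with $Nbx=0$. Since $\sum_{i=0}^{2K-1}(-1)^i\chi(p_i)=-\psi(\gamma_1\otimes\dots\otimes\gamma_{2K})$, Equation~\eqref{eq:eta} shows that $\psi(x)\neq0$.
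\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:J}]
The elements $\gamma\in\Gamma^+$ with $\gamma(t)>t+L$ for some $t$ span an ideal of the semigroup algebra $\Q\Gamma^+$. This ideal contains every product of $L+1$ elements of $\Gamma^+$. It contains neither $\zeta$ nor any factor of a factorization of $\zeta$ in $\Gamma^+$. Let $J$ be the subalgebra of the quotient generated by the finitely many entries of the element $x$ of Lemma~\ref{lem:cycle}. Then $J^{L+1}=0$, and $J$ has a finite basis consisting of elements of $\Gamma^+$. We regard $x$ as an element of $J^{\otimes 2K}$.

On basis elements define $\varphi(\gamma,\gamma')=\chi(\gamma)$ if $\gamma\gamma'=\zeta$, and
\[
\tau([\gamma_1]\cdots[\gamma_k])=\frac1k\sum_{i=0}^{k-1}\chi(\gamma_1\cdots\gamma_i)\qquad\text{if }\gamma_1\cdots\gamma_k=\zeta.
\]
In all other cases the values are zero. Suppose that $\gamma_1\cdots\gamma_k=\zeta$. As $\zeta$ is central and $\chi(\zeta)=0$, moving the first $j$ letters to the end lowers $\tau$ by $\chi(\gamma_1\cdots\gamma_j)$. This proves~(1). Some entry $\gamma$ of $x$ has $\chi(\gamma)\neq0$. The pair $\gamma,\gamma^{-1}\zeta\in J$ gives~(2).

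Put $\xi=\Omega^K(Nx)$. Then~(3) holds, and traces vanish on $\xi$ by Lemma~\ref{lem:CS}. It remains to compute $\tau(\xi)$. Let $\gamma_1\cdots\gamma_{2K}=\zeta$. Let $\Sigma_0$ and $\Sigma_1$ be the sums of $\chi(\gamma_1\cdots\gamma_i)$ over the even and the odd $i\in\{0,\dots,2K-1\}$, respectively. Expand $\Omega^K$ and let $j$ be the number of pairs that are kept as two letters. Then
\begin{align*}
(-1)^K\tau\bigl(\Omega^K(\gamma_1\otimes\dots\otimes\gamma_{2K})\bigr)
&=\Sigma_0\sum_{j=0}^K\binom Kj\frac{(-1)^j}{K+j}+\Sigma_1\sum_{j=1}^K\binom{K-1}{j-1}\frac{(-1)^j}{K+j}\\
&=\Sigma_0\int_0^1t^{K-1}(1-t)^K\,dt-\Sigma_1\int_0^1t^K(1-t)^{K-1}\,dt.
\end{align*}
The two integrals are equal to the same number $\rho>0$, and $\Sigma_1-\Sigma_0=\psi(\gamma_1\otimes\dots\otimes\gamma_{2K})$. Moreover $\psi\lambda=\psi$ on such tensors, because $\chi(\zeta)=0$. Hence $\tau(\xi)=\pm2K\rho\,\psi(x)\neq0$.
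\end{proof}

\section{Central extensions of matrix algebras}
\label{matrices}

Fix $r\geq1$ and put $K=4r-3$ and $M=2K$. Let $J$, $\varphi$, $\tau$ and $\xi$ be as in Proposition~\ref{pro:J}. Extend $\varphi$ to $\Q1\oplus J$ by $\varphi(1,-)=\varphi(-,1)=0$. By Proposition~\ref{pro:J}(1), $\varphi$ is skew-symmetric and
\[
\varphi(ab,c)+\varphi(bc,a)+\varphi(ca,b)=0.
\]
So it defines a central extension of every matrix Lie algebra over $\Q1\oplus J$, as in~\cite{KL}.

Let $m\geq1$. We consider square matrices of size $(m+2)M$. The first $2M$ indices form the \emph{top}, and the others are divided into $m$ \emph{blocks} of size $M$. Let $C_0$ be the space of rational matrices supported in the top rows and the non-top columns. Let $C$ be the associative algebra $\Mat_{(m+2)M}(J)\oplus C_0$.

\begin{defn}
Let $\g_{r,m}$ be the Lie algebra $C\oplus\Q z$, where $z$ is central and
\[
[Y,Y']=YY'-Y'Y+\sum_{i,j}\varphi(Y_{ij},Y'_{ji})\,z,\qquad Y,Y'\in C.
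\]
\end{defn}

\begin{lem}
\label{lem:basic}
The Lie algebra $\g=\g_{r,m}$ is nilpotent of class at most $32K+2$, and $z\in[\g,\g]$. For fixed $r$ one has $\dim\g=O(m^2)$.
\end{lem}

\begin{proof}
Since $C_0^2=0$ and $J^{16K+1}=0$, we have $C^{32K+2}=0$. This bounds the class. For $a,b$ as in Proposition~\ref{pro:J}(2), $[ae_{11},be_{11}]=\varphi(a,b)z$. The last claim is clear.
\end{proof}

We identify $\Mat_{2M}(J)$ with the top corner of $C$. An element of this corner is \emph{elementary} if it has the form $vXw$, where $X\in\Mat_M(J)$, and $v$ and $w$ are rational matrices of sizes $2M\times M$ and $M\times2M$ with $wv=0$. Let $\fI$ be the two-sided ideal of $\cU(\g_{r,m})$ generated by the $r$-th powers, taken in the enveloping algebra, of the elementary elements.

\begin{thm}
\label{thm:ideal}
The central element $z$ belongs to $\fI$.
\end{thm}

\begin{proof}
Write $\g=\g_{r,m}$ and assume that $z\notin\fI$. The group $\GL_{2M}(\Q)$ acts on $\g$ by conjugation on the top indices. It fixes $z$ and preserves $\fI$, and $\cU(\g)$ is a sum of finite-dimensional rational modules. By complete reducibility there is an invariant linear map $F\colon\cU(\g)\to\Q$ with $F(\fI)=0$ and $F(z)=1$.

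Let $B=\Mat_{2M}(P)$. By Proposition~\ref{pro:J}(1),
\[
\theta\colon B\to\g,\qquad\theta(Y)=\bar Y+\tau(\tr Y)z,
\]
is a $\GL_{2M}(\Q)$-equivariant homomorphism of Lie algebras. It extends to an algebra map $\theta\colon(\cU(B),\circ)\to\cU(\g)$. We view $\Mat_M(P)$ as the upper left corner of $B$.

We first use the commutative product. For a word $w=[a_1]\cdots[a_k]$ with $k\leq M$ put
\[
f(w)=(-1)^{k-1}F\theta\bigl(([a_1]e_{12})\cdot([a_2]e_{23})\cdots([a_k]e_{k1})\bigr),
\]
and put $f(w)=0$ for longer words. The product $\cdot$ is commutative and $F$ is invariant under cyclic permutations of the indices $1,\dots,k$. Hence $f$ is invariant under rotations of words, that is, $f$ is a trace.

We now compute $f(w)$, for $k\leq M$, with the product $\circ$. Let
\[
u=1-\sum_{i=1}^{k-1}t_i[a_i]e_{i,i+1},\qquad Y=u^{-1}t_k[a_k]e_{k1},
\]
as matrices of size $M$. Then
\begin{equation}
\label{eq:arcs}
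\begin{aligned}
u^{-1}-1&=\sum_{1\leq i<j\leq k}t_i\cdots t_{j-1}[a_i]\cdots[a_{j-1}]e_{ij},\\
Y&=\sum_{i=1}^kt_i\cdots t_k[a_i]\cdots[a_k]e_{i1}.
\end{aligned}
\end{equation}
Since $t_k^2=0$, we have $E(Y)=1+Y$. By Lemma~\ref{lem:E},
\[
f(w)=\bigl\langle F\theta E(u-1+t_k[a_k]e_{k1})\bigr\rangle=\bigl\langle F\theta\bigl(E(u-1)\circ(1+Y)\bigr)\bigr\rangle .
\]
The element $E(u-1)$ does not involve $t_k$, and $\tr Y=t_1\cdots t_k\,w$. Therefore
\begin{equation}
\label{eq:Psi}
f(w)=\Psi(w)+\tau(w),\qquad\text{where }\Psi(w)=\bigl\langle F\bigl(\theta E(u-1)\,\bar Y\bigr)\bigr\rangle .
\end{equation}
The element $\xi$ only involves words of length at most $M$. By~\eqref{eq:Psi} and Proposition~\ref{pro:J}(4), we reach a contradiction if we prove that $\Psi(\xi)=0$.

By Lemma~\ref{lem:E}(2),
\[
E(\diag(u,u^{-1})-1)=E(u-1)\circ E(\diag(1,u^{-1})-1).
\]
Consider the diagonal torus acting on the indices $M+1,\dots,2M$, with coordinate characters $\varepsilon_i$. It fixes $E(u-1)$ and $\bar Y$. The coefficient of $\prod_{i\in I}t_i$ in $E(\diag(1,u^{-1})-1)$ has weight $\sum_{i\in I}(\varepsilon_{M+i}-\varepsilon_{M+i+1})$, and this is nonzero for $I\neq\emptyset$. As $F$ vanishes on vectors of nonzero weight,
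\[
\Psi(w)=\bigl\langle F\bigl(\theta E(\diag(u,u^{-1})-1)\,\bar Y\bigr)\bigr\rangle .
\]

We use the following form of Whitehead's lemma, which is checked by multiplying out:
\[
\diag(u,u^{-1})=(1+n_1\otimes X_1)(1+n_2\otimes X_2)(1+n_3\otimes X_3),
\]
where $X_1=u^{-1}-1$, $X_2=u-1$, $X_3=1-u^{-1}$ and
\[
n_1=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
n_2=\begin{pmatrix}1&-1\\1&-1\end{pmatrix},\qquad
n_3=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
Each $n_s$ has rank one and square zero. Hence $n_s\otimes\Mat_M(P)$ has zero multiplication, and $\theta(n_s\otimes X)=n_s\otimes\bar X$. Also $n_s\otimes\Mat_M(J)$ is an abelian subalgebra of $\g$ that consists of elementary elements. By polarization, every product of $r$ of its elements lies in $\fI$. Now Lemma~\ref{lem:E} yields
\begin{equation}
\label{eq:short}
\Psi(w)=\sum_{0\leq d_1,d_2,d_3<r}\frac{\bigl\langle F\bigl((n_1\otimes\bar X_1)^{d_1}(n_2\otimes\bar X_2)^{d_2}(n_3\otimes\bar X_3)^{d_3}\,\bar Y\bigr)\bigr\rangle}{d_1!\,d_2!\,d_3!},
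\end{equation}
where all products are taken in $\cU(\g)\otimes\Lambda$.

Expand a summand of~\eqref{eq:short} using~\eqref{eq:arcs}. Each of its $l=d_1+d_2+d_3+1$ factors contributes a subword of $w$. A term contributes to the coefficient of $t_1\cdots t_k$ exactly when these subwords, in some order, form a factorization $w=w_1\cdots w_l$. The subword $w_l$ comes from $\bar Y$, and the $d_2$ subwords that come from $\bar X_2$ are single letters. The matrix indices that occur are the starting positions $1=i_1<\dots<i_l$ of the subwords. Since $F$ is invariant under simultaneous permutations of the two halves of the top, we may replace these indices by $1,\dots,l$.

It follows that, on words of length at most $M$, the map $\Psi$ is a finite sum of maps of the form
\begin{equation}
\label{eq:cuts}
w\longmapsto\sum_{\substack{w=w_1\cdots w_l\\ w_i\text{ is a letter for }i\in\Sigma}}\Phi(\bar w_1,\dots,\bar w_l).
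\end{equation}
Here the subwords are nonempty, $\Phi$ is a multilinear form on $J$, $l\leq3r-2$, and $\Sigma\subseteq\{1,\dots,l\}$ has at most $r-1$ elements.

We claim that~\eqref{eq:cuts} vanishes on $\Omega(a_1,b_1)\cdots\Omega(a_K,b_K)$. A term of the resulting sum is given by choosing $[a_j][b_j]$ or $-[a_jb_j]$ for each $j$, and then a factorization. Call $j$ \emph{active} if the factorization separates $[a_j]$ from $[b_j]$, or if $[a_jb_j]$ is one of the $w_i$ with $i\in\Sigma$. At most $l-1+|\Sigma|\leq4r-4<K$ indices are active. Exchange $[a_j][b_j]$ and $-[a_jb_j]$ for the least inactive $j$. This preserves the set of active indices and the elements $\bar w_i$, so it is a sign-reversing involution on the terms. The claim follows, and Proposition~\ref{pro:J}(3) gives $\Psi(\xi)=0$.
\end{proof}

\begin{cor}
\label{cor:dimension}
Let $V$ be a finite-dimensional $\g_{r,m}$-module over a field of characteristic zero. If $z$ acts nontrivially, then $(\dim V)^2\geq m^r/r!$.
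\end{cor}

\begin{proof}
By Theorem~\ref{thm:ideal}, some elementary element $Y=vXw$ acts with nonzero $r$-th power. For $1\leq i\leq m$ let $y_i\in C_0$ be the matrix $v$, placed in the top rows and the columns of the $i$-th block. Let $x_i$ be the matrix $Xw$, placed in the rows of the $i$-th block and the top columns. Since $wv=0$ and $\varphi(1,-)=0$,
\[
[y_i,x_j]=\delta_{ij}Y,\qquad[x_i,x_j]=[Y,x_i]=[Y,y_i]=0 .
\]
Assume that $\sum_{|\alpha|=r}c_\alpha x^\alpha$ acts as zero on $V$. Applying $\prod_i(\operatorname{ad}y_i)^{\alpha_i}$ shows that $\alpha!\,c_\alpha Y^r$ acts as zero, so $c_\alpha=0$. Thus the monomials $x^\alpha$ of degree $r$ give linearly independent operators on $V$. There are $\binom{m+r-1}{r}\geq m^r/r!$ of them.
\end{proof}

\begin{cor}
\label{cor:g}
For each $d\geq1$ there are a nilpotent Lie algebra $\g_d$ over $\Q$, of class at most $550d$ and of finite dimension $n$, and a nonzero element $z\in[\g_d,\g_d]$ that acts as zero on every module of dimension at most $(n+1)^d$ over a field of characteristic zero.
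\end{cor}

\begin{proof}
Take $r=4d+1$, so that $K=16d+1$. By Lemma~\ref{lem:basic}, $\g_{r,m}$ has class at most $512d+34$, and its dimension $n$ satisfies $(n+1)^{2d}=O(m^{4d})$. For large $m$ this is less than $m^r/r!$. For such an $m$, Corollary~\ref{cor:dimension} shows that $\g_d=\g_{r,m}$ has the required property.
\end{proof}

\section{Polynomial structures}
\label{polynomial}

We use Malcev's theory as presented in~\cite[Chapter II]{Raghunathan}. Let $\g_d$, $n$ and $z$ be as in Corollary~\ref{cor:g}. Let $H_d$ be a lattice of the Lie group $\exp(\g_d\otimes\R)$ contained in $\exp(\g_d)$. It is a finitely generated torsion-free nilpotent group of class at most $550d$ and Hirsch length $n$.

\begin{lem}
\label{lem:group}
The group $H_d$ has no faithful complex representation of dimension at most $(n+1)^d$.
\end{lem}

\begin{proof}
Let $\rho\colon H_d\to\GL(V)$ be faithful. The identity component of the Zariski closure of the image is a connected nilpotent algebraic group. Hence it is the direct product of a torus and a unipotent group~\cite[\S10]{Borel}. Let $H'$ be its preimage, which has finite index in $H_d$.

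Projecting onto the unipotent factor gives a unipotent representation $\rho_u$ of $H'$ on $V$, which agrees with $\rho$ on $[H',H']$. Being unipotent, $\rho_u$ comes from a representation of $\g_d$ on $V$. Since $z\in[\g_d,\g_d]$, we have $\exp(jz)\in[H',H']$ for some $j\geq1$. Thus $z$ acts nontrivially, and $\dim V>(n+1)^d$.
\end{proof}

\begin{thm}
\label{thm:main}
The group $H_d$ has no polynomial structure of degree at most $d$. Consequently
\[
\frac{c}{550}<D(c)\leq c-1\qquad\text{for all }c\geq2.
\]
\end{thm}

\begin{proof}
Assume that $H_d$ has such a structure on $\R^{n'}$. Since $H_d$ is torsion-free, the action is free and the quotient is a closed aspherical manifold. Hence $n'$ is the cohomological dimension of $H_d$, which is $n$.

Let $W$ be the span of all translates of the coordinate functions. It is a faithful $H_d$-module, and it consists of polynomials of degree at most $d$. Thus $\dim W\leq\binom{n+d}{d}\leq(n+1)^d$, which contradicts Lemma~\ref{lem:group}.

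Taking $d=\lfloor c/550\rfloor$ gives the lower bound for $c\geq550$; for smaller $c$ it is trivial. For the upper bound, let a group of class at most $c$ act on its real Malcev completion by left translations. In exponential coordinates these have degree at most $c-1$, by the Baker--Campbell--Hausdorff formula.
\end{proof}

\begin{rem}
The affine defect is defined in~\cite{DIL} by means of polynomial structures of a special triangular form. Theorem~\ref{thm:main} concerns arbitrary structures, so it applies to those as well. It determines the order of growth of $D(c)$, but not its exact value.
\end{rem}

\section{Bijective $1$-cocycles and skew braces}
\label{cocycles}

Let $\g$ and $\h$ be Lie algebras and $\rho\colon\g\to\operatorname{Der}\h$ a homomorphism. A \emph{bijective $1$-cocycle} is a linear isomorphism $\pi\colon\g\to\h$ such that
\[
\pi([x,y])=[\pi(x),\pi(y)]+\rho(x)\pi(y)-\rho(y)\pi(x),\qquad x,y\in\g.
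\]
Over an algebraically closed field of characteristic zero, these correspond to Hopf braces with $(A,\circ)\simeq\cU(\g)$ and $(A,\cdot)\simeq\cU(\h)$, see~\cite[\S1 and \S4]{AGV}. They also arise from simply transitive actions on nilpotent Lie groups by affine transformations, see~\cite{DO}.

For nilpotent $\g$ one can always take $\h=\g$, whereas Milnor's problem asks for an abelian $\h$. We show that in general the class can only be lowered by a constant factor.

\begin{thm}
Let $k$ be a field of characteristic zero. There is no bijective $1$-cocycle from $\g_d\otimes k$ to a nilpotent Lie algebra of class at most $d$.
\end{thm}

\begin{proof}
Let $\pi\colon\g_d\otimes k\to\h$ be such a cocycle, and let $\omega$ be the augmentation ideal of $\cU(\h)$. The formula
\[
x\circ a=\pi(x)a+\rho(x)(a),\qquad a\in\cU(\h),
\]
defines an action of $\g_d$ that preserves $\omega^{d+1}$. The quotient $\cU(\h)/\omega^{d+1}$ has dimension at most $(n+1)^d$. Since $\h$ has class at most $d$, we have $\h\cap\omega^{d+1}=0$, see~\cite{Birkhoff}. Hence $z\circ1=\pi(z)$ is nonzero in the quotient. This contradicts Corollary~\ref{cor:g}.
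\end{proof}

A \emph{skew brace} is a set $A$ with two group structures satisfying $a\circ(bc)=(a\circ b)a^{-1}(a\circ c)$, see~\cite{GV}. Bachiller used a counterexample to Milnor's question to find $p$-groups that are not of the form $(A,\circ)$ with $(A,\cdot)$ abelian~\cite{Bachiller}. The next result extends this to every nilpotency class.

Fix a basis of $\g_d$ that contains $z$. For large primes $p$ we can reduce $\g_d$ modulo $p$. Let $G_{d,p}$ be the associated group under the Lazard correspondence~\cite{Khukhro}. It has order $p^n$, exponent $p$ and class at most $550d$.

\begin{cor}
For all sufficiently large $p$, if $A$ is a skew brace with $(A,\circ)\simeq G_{d,p}$, then $(A,\cdot)$ has nilpotency class greater than $d$.
\end{cor}

\begin{proof}
Let $p>\max\{2n,(n+1)^d\}$ and assume that $(A,\cdot)$ has class at most $d$. The group $(A,\circ)$ acts on $(A,\cdot)$ by the automorphisms $b\mapsto a^{-1}(a\circ b)$. The semidirect product has order $p^{2n}$, so its class is less than $p$. It is generated by the subgroups $\{(1,a)\}$ and $\{(a,a)\}$, both isomorphic to $(A,\circ)$. By the Lazard correspondence it has exponent $p$, and hence so does $(A,\cdot)$.

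Let $\omega$ be the augmentation ideal of the group algebra $\F_pA$ of $(A,\cdot)$. By Jennings' theorem~\cite{Jennings}, $a-1\in\omega^{d+1}$ only for $a=1$. Thus left $\circ$-multiplication is a faithful action of $G_{d,p}$ on $\F_pA/\omega^{d+1}$. This space has dimension at most $(n+1)^d<p$, so taking logarithms gives a faithful module for the reduction of $\g_d$.

If this happened for infinitely many $p$, an ultraproduct would give a faithful $\g_d$-module of dimension at most $(n+1)^d$ in characteristic zero. This is impossible by Corollary~\ref{cor:g}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGV}
I.~Angiono, C.~Galindo, and L.~Vendramin.
Hopf braces and Yang--Baxter operators.
{\em Proc. Amer. Math. Soc.}, 145:1981--1995, 2017.

\bibitem{Bachiller}
D.~Bachiller.
Counterexample to a conjecture about braces.
{\em J. Algebra}, 453:160--176, 2016.

\bibitem{Benoist}
Y.~Benoist.
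Une nilvari\'et\'e non affine.
{\em J. Differential Geom.}, 41:21--52, 1995.

\bibitem{BD}
Y.~Benoist and K.~Dekimpe.
The uniqueness of polynomial crystallographic actions.
{\em Math. Ann.}, 322:563--571, 2002.

\bibitem{Birkhoff}
G.~Birkhoff.
Representability of Lie algebras and Lie groups by matrices.
{\em Ann. of Math.}, 38:526--532, 1937.

\bibitem{Borel}
A.~Borel.
{\em Linear algebraic groups}. Second edition, Springer, 1991.

\bibitem{Burde}
D.~Burde.
Affine cohomology classes for filiform Lie algebras.
{\em arXiv:2601.09466}.

\bibitem{BEG}
D.~Burde, B.~Eick, and W.~de Graaf.
Computing faithful representations for nilpotent Lie algebras.
{\em arXiv:0807.2345}.

\bibitem{BG}
D.~Burde and F.~Grunewald.
Modules for certain Lie algebras of maximal class.
{\em J. Pure Appl. Algebra}, 99:239--254, 1995.

\bibitem{BM}
D.~Burde and W.~A. Moens.
Faithful Lie algebra modules and quotients of the universal enveloping algebra.
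{\em arXiv:1006.2062}.

\bibitem{Burghelea}
D.~Burghelea.
The cyclic homology of the group rings.
{\em Comment. Math. Helv.}, 60:354--365, 1985.

\bibitem{DI}
K.~Dekimpe and P.~Igodt.
Polycyclic-by-finite groups admit a bounded-degree polynomial structure.
{\em Invent. Math.}, 129:121--140, 1997.

\bibitem{DIL}
K.~Dekimpe, P.~Igodt, and K.~B. Lee.
Polynomial structures for nilpotent groups.
{\em Trans. Amer. Math. Soc.}, 348:77--97, 1996.

\bibitem{DO}
J.~Der\'e and M.~Origlia.
Complete post-Lie algebra structures for general $c$-step nilpotent Lie algebras.
{\em arXiv:2612.06089}.

\bibitem{Frigerio}
R.~Frigerio.
{\em Bounded cohomology of discrete groups}. American Mathematical Society, 2017.

\bibitem{GS}
\'E.~Ghys and V.~Sergiescu.
Sur un groupe remarquable de diff\'eomorphismes du cercle.
{\em Comment. Math. Helv.}, 62:185--239, 1987.

\bibitem{GV}
L.~Guarnieri and L.~Vendramin.
Skew braces and the Yang--Baxter equation.
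{\em Math. Comp.}, 86:2519--2534, 2017.

\bibitem{Jennings}
S.~A. Jennings.
The structure of the group ring of a $p$-group over a modular field.
{\em Trans. Amer. Math. Soc.}, 50:175--185, 1941.

\bibitem{KL}
C.~Kassel and J.-L. Loday.
Extensions centrales d'alg\`ebres de Lie.
{\em Ann. Inst. Fourier}, 32(4):119--142, 1982.

\bibitem{Khukhro}
E.~I. Khukhro.
{\em $p$-automorphisms of finite $p$-groups}. Cambridge University Press, 1998.

\bibitem{Loday}
J.-L. Loday.
{\em Cyclic homology}. Second edition, Springer, 1998.

\bibitem{Meshulam}
R.~Meshulam.
The clique complex and hypergraph matching.
{\em Combinatorica}, 21:89--94, 2001.

\bibitem{Milnor}
J.~Milnor.
On fundamental groups of complete affinely flat manifolds.
{\em Adv. Math.}, 25:178--187, 1977.

\bibitem{OG}
J.-M. Oudom and D.~Guin.
On the Lie enveloping algebra of a pre-Lie algebra.
{\em J. K-Theory}, 2:147--167, 2008.

\bibitem{Quillen1}
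D.~Quillen.
Algebra cochains and cyclic cohomology.
{\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 68:139--174, 1988.

\bibitem{Quillen2}
D.~Quillen.
Cyclic homology and algebra extensions.
{\em K-Theory}, 3:205--246, 1989.

\bibitem{Raghunathan}
M.~S. Raghunathan.
{\em Discrete subgroups of Lie groups}. Springer, 1972.

\bibitem{Scheuneman}
J.~Scheuneman.
Affine structures on three-step nilpotent Lie algebras.
{\em Proc. Amer. Math. Soc.}, 46:451--454, 1974.

\end{thebibliography}

\end{document}
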